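\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\B{\mathcal B}
\newcommand\cL{\mathcal L}
\newcommand\Kh{\mathrm{Kh}}
\newcommand\Pin{\mathrm{Pin}}
\newcommand\Spin{\mathrm{Spin}}
\newcommand\RP{\mathbb{RP}}
\newcommand\CP{\mathbb{CP}}

\begin{document}
\title{Even and odd Khovanov homology from instantons of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an instanton Floer homology for links in $S^3$ from representations of the link group in $\Pin(n+1)$ which send meridians to reflections. For large $n$ it is the target of a spectral sequence over $\Z$, which starts at Khovanov homology when $n$ is even and at odd Khovanov homology when $n$ is odd. The only possible differentials have bidegree $(4k+1,8k)$. In particular, the $\delta$-grading and the quantum grading modulo eight pass to the limit, where they are given by spectral flow.
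\end{abstract}
\maketitle

\section{Introduction}

The Jones polynomial has two categorifications with the same reduction modulo two: Khovanov's homology $\Kh$ \cite{Kh}, built from symmetric algebras, and the odd homology $\Kh'$ of Ozsv\'ath, Rasmussen and Szab\'o \cite{ORS}, built from exterior algebras. Following the model of \cite{OS}, each has been related to gauge theory. Kronheimer and Mrowka found a spectral sequence from $\Kh$ to singular $SU(2)$ instanton homology \cite{KM2}. Scaduto \cite{Sca}, Daemi \cite{Dae}, and Qiu and Ye \cite{QY} found spectral sequences from $\Kh'$ to Floer homologies of the branched double cover.

We show here that both homologies come from a single gauge theory, and that they are distinguished by the parity of the rank of a vector bundle. When the rank is large, the gauge theory also retains much of the bigrading.

\subsection{Reflection representations}

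Fix $n\geq 8$ and put $N=n+1$. Let $\Pin(N)$ be the group generated by the unit sphere $S^n\subset\R^N$ in the Clifford algebra with $v^2=-|v|^2$. It double covers $O(N)$, and $v\in S^n$ covers the reflection in $v^\perp$. For a link $L$ and a base point $y\notin L$, set
\[
R_n(L)=\{\rho\colon\pi_1(S^3\setminus L,y)\to\Pin(N)\mid \rho(\mu)\in S^n\text{ for each meridian }\mu\}.
\]
For the unlink of $k$ components this is $(S^n)^k$. Its cohomology is $\Z[x_1,\dots,x_k]/(x_i^2)$ if $n$ is even, and the exterior algebra on $x_1,\dots,x_k$ if $n$ is odd.

\begin{definition}
Let $S$ be a link in a three-manifold $X$, or a surface in a four-manifold $X$. Regard $X$ as an orbifold with cone angle $\pi$ along $S$. A \emph{reflection connection} is a $\Pin(N)$ connection on $X\setminus S$ whose associated $O(N)$ connection extends over the orbifold, with isotropy acting by a reflection. A \emph{frame} is a point in the fiber of the principal bundle over the base point.
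\end{definition}

Let $\B(L)$ be the space of isomorphism classes of framed reflection connections on $(S^3,L)$. It is a Banach manifold, on which $\Pin(N)$ acts by changing the frame. The critical set of the Chern--Simons functional is $R_n(L)$.

\subsection{The chain complex}

We will see that $\pi_1\B(L)=\Z$. The complex $C_n(L)$ is the Morse complex of the Chern--Simons functional on the universal cover of $\B(L)$. Reducible connections obstruct equivariant transversality, so we allow perturbations of the flow which depend on the frame.

\begin{theorem}\label{thm:inv}
The homology $I_n(L)$ of $C_n(L)$ is a link invariant. It is a relatively $\Z$-graded abelian group, finitely generated in each degree, and periodic with period $4(n-1)$.
\end{theorem}

\begin{prop}\label{prop:triangle}
If $L_2,L_1,L_0$ form an unoriented skein triple, ordered as in \cite{KM2}, there is an exact sequence
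\[
\cdots\to I_n(L_2)\to I_n(L_1)\to I_n(L_0)\to I_n(L_2)\to\cdots.
\]
\end{prop}

\subsection{The spectral sequence}

Write $K_n$ for the unreduced homology $\Kh$ if $n$ is even, and for the unreduced homology $\Kh'$ if $n$ is odd. Let $t$ and $q$ be the homological and quantum gradings, and let $\overline L$ be the mirror of $L$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $L$ be a link of $\ell$ components with a diagram of $c$ crossings, and let $n\geq 2c+\ell+8$. With coefficients in $\Z$ or in a field, there is a spectral sequence
\[
E_2=K_n(\overline L)\otimes\Z[\Lambda^{\pm1}]\ \Longrightarrow\ I_n(L).
\]
Up to an overall shift, $K_n^{t,q}\Lambda^j$ lies in degree $nq/2-t-4(n-1)j$. For $r\ge2$ the differential $d_r$ vanishes unless $r=4k+1$, and $d_{4k+1}$ maps $K_n^{t,q}\Lambda^j$ to $K_n^{t+4k+1,\,q+8k}\Lambda^{j+k}$ on the corresponding subquotients.
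\end{theorem}

Thus Khovanov homology survives to the fifth page. With $\delta=q/2-t$, the degree is $(n-1)q/2+\delta$ modulo $4(n-1)$. Since $n-1$ exceeds the range of $\delta$, the Floer grading determines the relative $\delta$-grading and the relative quantum grading modulo $8$. Only a $\Z/4$ grading is available on the targets in \cite{KM2,Sca}.

Let $\overline I_n(L)$ be the sum of $4(n-1)$ consecutive graded pieces of $I_n(L)$.

\begin{cor}\label{cor:iso}
Let $n$ be as in Theorem~\ref{thm:main} and let $\F$ be a field. Suppose that no two bidegrees in the support of $K_n(\overline L;\F)$ differ by $(4k+1,8k)$ with $k\geq1$. Then $\overline I_n(L;\F)\cong K_n(\overline L;\F)$. If in addition $\F=\Z/2$ and $R_n(L)$ is Morse--Bott nondegenerate, then
\[
\dim\Kh(L;\Z/2)\leq\dim H_*(R_n(L);\Z/2).
\]
\end{cor}

One would like to remove the hypothesis on the support, and so obtain a gauge-theoretic definition of Khovanov homology for all links. We have not achieved this, and we do not expect it to be possible over $\mathbb Q$. We leave the case of characteristic two as a conjecture.

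\begin{conjecture}
For every link $L$ and all sufficiently large $n$, $\overline I_n(L;\Z/2)\cong\Kh(\overline L;\Z/2)$.
\end{conjecture}

At the level of representation varieties, the cases $n=1,2,3$ correspond to the theories of \cite{Dae}, \cite{KM2} and \cite{Sca} respectively. Our proof follows the plan of \cite{KM2}, and uses its families of metrics; see also \cite{Blo,Sca}. Floer theory on framed $SU(2)$ and $SO(3)$ connections was developed in \cite{AB,ME}. Products of spheres as models for the even and odd algebras appear in \cite{SS,ENW}. The new ingredients are the treatment of reducibles and of bubbling along the base point, the classification of the least-energy instantons in the skein triangle for large rank, and the use of large $n$ to separate the gradings.

In Section~\ref{sec:pert} we construct the perturbations and prove compactness. Theorem~\ref{thm:inv} is proved in Section~\ref{sec:inv}, Proposition~\ref{prop:triangle} in Section~\ref{sec:skein}, and Theorem~\ref{thm:main} in Section~\ref{sec:cube}. Section~\ref{sec:calc} contains the proof of the corollary and an example.

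\section{Existence of perturbations}\label{sec:pert}

We take the following standard analysis as known. Its proofs do not depend on the compact structure group, and apply to orbifolds by working in local covers.

\begin{itemize}
\item[(A1)] A sequence of connections with bounded energy and with $F^+$ bounded in $L^\infty$ has a subsequence which converges, after gauge transformations and off a finite set, weakly in $L^p_{1,\mathrm{loc}}$ for all $p$. The singularities of the limit are removable, and the lost charge is carried by trees of instantons on $S^4$ or $S^4/(\Z/2)$. Holonomy perturbations are compatible with this convergence. See \cite{Don,Kro,KM1}.
\item[(A2)] On cylindrical ends with Morse--Bott critical sets, finite-energy solutions converge exponentially. Their moduli spaces are Fredholm, and regular broken solutions with transverse limit maps can be glued, compatibly with indices and determinant lines. When the limits are left free, the cokernel at an unperturbed framed solution is the space of $L^2$ harmonic self-dual forms with values in the adjoint bundle. See \cite{MMR,Tau,Don,AB}.
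\item[(A3)] If $H$ is self-adjoint and a path $z$ satisfies $\|\dot z+Hz\|\leq C\|z\|$, then $z$ vanishes everywhere or nowhere \cite[\S7.1]{KMbook}.
\end{itemize}

\subsection{Topology and index}

Let $\kappa=-\frac12\int p_1$, computed from the $O(N)$ connection. The basic instanton on $S^4$ has $\kappa=1$. An anti-self-dual connection has $\kappa\geq0$, with equality only if it is flat. Cobordisms in $\R\times S^3$ will avoid the \emph{base line} $\R\times\{y\}$, and frames will be parallel along it.

\begin{lemma}\label{lem:top}
The space $\B(L)$ is connected, with $\pi_1=\Z$ and $\pi_2=0$. On a cobordism, the framed reflection connections with fixed limits have simply connected components. These components are distinguished by $\kappa$, which ranges over a coset of $\Z$. The assertion about $\kappa$ also holds for surfaces in $B^4$.
\end{lemma}

\begin{proof}
The determinant of a reflection connection defines the branched double cover. With this cover fixed, the bundle has a unique local model, with automorphism group $\Spin(N)$ away from the singular set and $\Spin(n)$ along it. For $n\geq8$, the only nonzero homotopy group of either group in degrees at most six is $\pi_3=\Z$. The inclusion is an isomorphism on $\pi_3$, and automorphisms act trivially on it.

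Obstruction theory now identifies $\pi_j$ of the space of bundles on $X$, fixed on $X_0$, with $H^{4-j}(X,X_0;\Z)$ for $j\le2$. For $j=0$ this is an affine identification, and differences are measured by $p_1/2$. Take $X_0$ to be the base point, the union of the boundary and the base line, or the boundary of $B^4$.
\end{proof}

\begin{lemma}\label{lem:index}
Let $S$ be a surface in $B^4$ or $I\times S^3$ whose boundary links are unlinks. Let $\widehat S\subset S^4$ be obtained by capping with standard disks. The framed moduli space on $S$, with free limits, has formal dimension
\begin{equation}\label{eq:index}
4(n-1)\kappa+n\Big(\frac{\chi(\widehat S)}2+\frac{\widehat S\cdot\widehat S}4\Big).
\end{equation}
On any cobordism, increasing $\kappa$ by one increases the dimension by $4(n-1)$.
\end{lemma}

\begin{proof}
The orbifold group of an unlink is a free product of groups of order two, so $R_n$ is Morse--Bott. The flat moduli space of a cap is regular and maps diffeomorphically onto $R_n$. We may therefore work with $\widehat S$.

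Let $\Sigma$ be the branched double cover. By the equivariant index theorem, the dimension is $-2p_1(\mathrm{ad})=4(N-2)\kappa$ plus a term depending only on $n$ and $\widehat S$. This involves only the $O(N)$ bundle, so we may evaluate the second term at the flat connection whose holonomy is generated by one reflection. Its adjoint bundle is the sum of a trivial $\mathfrak{so}(n)$ and $n$ copies of the sign line, so the framed dimension is $n(1+b_1(\Sigma)-b^+(\Sigma))$. Now use $\chi(\Sigma)=4-\chi(\widehat S)$ and $\sigma(\Sigma)=-\widehat S\cdot\widehat S/2$. The last assertion follows by excision.
\end{proof}

\subsection{The perturbed flow}

We first perturb the functional by a cylinder function $h$, in the sense of \cite[\S3.2]{KM1}. This is an invariant function of holonomies, averaged over thin solid tori.

\begin{lemma}
For suitable small $h$, the critical set of $\cL=CS+h$ in $\B(L)$ is a finite union of nondegenerate orbits.
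\end{lemma}

\begin{proof}
This is Wasserman's argument \cite{Was}. The critical set is compact, and only finitely many orbit types occur near it. Holonomy along finitely many loops gives an equivariant map $\mathcal H\colon\B(L)\to\Pin(N)^r$ which is injective on the critical set and on the kernels of the Hessians.

Suppose that the critical orbits with stabilizer strictly larger than $\Gamma$ are nondegenerate. On the locus with stabilizer exactly $\Gamma$, invariant functions of $\mathcal H$ supply all kernel directions transverse to the orbits. By the Sard--Smale theorem we can make the critical orbits there nondegenerate within that locus; they are then finite in number. Near each such orbit $O$, add a small multiple of the squared distance to $\mathcal H(O)$, averaged over sufficiently thin tori. Its Hessian is positive on the remaining kernel, so $O$ becomes nondegenerate. Nondegeneracy is an open condition, so we may proceed to the next orbit type.
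\end{proof}

For unlinks we instead take $h=0$. In either case the critical set $\mathcal C$ is a compact Morse--Bott manifold.

Next we perturb the flow. Choose a ball $U\subset S^3\setminus L$, a path from $y$ to its center, and a one-form $\omega$ supported in $U$ with values in $\mathfrak{so}(N)$. Given a connection $B$ with frame $p$, transport $p$ along the path and then radially. This turns $\omega$ into an adjoint-valued form $\omega_{B,p}$. An \emph{elementary perturbation} is
\[
V(B,p)=\beta(B)\,f(\mathcal H(B,p))\,\omega_{B,p}.
\]
Here $\mathcal H$ is any finite collection of based holonomies, $f$ is any smooth function, and $\beta$ is a smooth function of finitely many cylinder functions which vanishes on an $L^2_1$ neighborhood of $\mathcal C$.

Parallel transport solves a linear differential equation. It follows that $V$ is uniformly bounded in $C^0$, and is a smooth map from $C^{k,\alpha}$ to itself and from $L^2_k(S^3)$ to itself for $k\geq2$. By Uhlenbeck compactness in dimension three, $\|\nabla\cL\|_{L^2}$ is bounded below on the support of $\beta$.

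Take a countable dense family of elementary perturbations, and form the Banach space of their sums with sufficiently rapidly decreasing coefficients. A small element $V$ of this space has the same mapping properties, vanishes to infinite order on $\mathcal C$, and satisfies $\|V\|_{L^2}\leq\frac12\|\nabla\cL\|_{L^2}$. We consider the equation
\begin{equation}\label{eq:flow}
\dot B=-\nabla\cL(B)+V(B,p),\qquad \dot p=0.
\end{equation}

Along a solution, $\frac{d}{dt}\cL\leq-\frac12\|\nabla\cL\|^2$, so the usual energy bounds hold. Since $V$ has order zero, it does not affect ellipticity, and solutions are smooth by Schauder estimates. Since $V$ is flat along $\mathcal C$, it does not change the asymptotic operators. So (A1) and (A2) apply.

Relative to a flat connection, \eqref{eq:flow} has the form $\dot b=-{*d}b+Q(b)$, with $Q$ smooth on $L^2_k$. Applying (A3) in $L^2_k$ and its dual gives unique continuation for \eqref{eq:flow} and for the adjoint of its linearization.

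\subsection{Compactness}

There is one new phenomenon. If a bubble forms on the base line, the frame of the limit may be discontinuous, and this changes the equation at later times. Let $J_1\subset\Spin(N)$ consist of the elements whose image in $SO(N)$ lies in a conjugate of $SU(2)\subset SO(4)$. For $k\geq2$, let $J_k$ consist of those whose image $u$ has $\operatorname{rank}(u-1)\leq4k$.

\begin{lemma}\label{lem:jump}
If charge $k$ concentrates at a point of the base line, the limiting frame jumps there by an element of $J_k$. Moreover
\[
\dim J_k+1\leq 4(n-1)k-4.
\]
\end{lemma}

\begin{proof}
The perturbation is bounded, so it disappears on rescaling, and the bubbles are ordinary instantons with charges $k_i$ adding to $k$. The curvature decays exponentially into the necks between them, and the necks contribute no holonomy in the limit. The jump is therefore a product of conjugates of holonomies of the bubbles, one for each bubble.

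By the ADHM construction \cite{ADHM}, a unitary instanton on $S^4$ with no trivial summand has rank at most $2c_2$. An orthogonal instanton of charge $k_i$ has $c_2=2k_i$ after complexification, so it reduces to $SO(4k_i)$. If $k_i=1$, it reduces further to one factor of $\Spin(4)$. This proves the first assertion.

A generic element of $J_1$ has centralizer locally isomorphic to $U(2)\times SO(N-4)$, and there is one parameter of conjugacy classes. Hence $\dim J_1=4N-13$, which gives equality in the asserted bound. If $k\geq2$ and $4k\leq N$, then
\[
\dim J_k\leq 4k(N-4k)+\dim SO(4k)=4kN-8k^2-2k,
\]
which suffices. If $4k>N$, it suffices to use $\dim J_k\leq N(N-1)/2$.
\end{proof}

A \emph{jumping solution} is a path $x(t)$ in $\B(L)$ satisfying \eqref{eq:flow} except at finitely many times, where $x(t+)=u\cdot x(t-)$ for some $u\in J_k$. We stratify the semialgebraic sets $J_k$ by manifolds, and regard the times and the elements $u$ as parameters.

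\begin{lemma}\label{lem:regular}
For generic $V$, all moduli spaces of solutions and of jumping solutions which are not contained in $\mathcal C$ are regular. Their limit maps can be made transverse to any given countable family of maps, and to one another.
\end{lemma}

\begin{proof}
It is enough to show that the universal linearization is onto when the limits are held fixed. By unique continuation, such a solution meets $\mathcal C$ at no finite time. On its positive tail $\cL$ decreases strictly to a critical value, while on its negative tail $\cL$ lies just below a critical value. Hence, for large $t_0$, the point $x(t_0)$ is visited only once.

Let $\eta$ annihilate the image of the universal linearization. Based holonomies separate points of $\B(L)$, so we can choose $f$ to localize an elementary perturbation near the time $t_0$. The forms $\omega_{B,p}$ include all adjoint-valued forms supported in a ball off $L$, whatever the stabilizer of $B$. So $\eta$ vanishes on the positive tail. By (A3) it vanishes as far back as the last jump. A jump is a diffeomorphism of $\B(L)$, so $\eta$ vanishes just before the jump as well. Continuing in this way gives $\eta=0$, and the Sard--Smale theorem finishes the proof.
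\end{proof}

\section{Topological invariance}\label{sec:inv}

We use Morse--Bott cascades \cite{Fra}. On each component of the preimage of $\mathcal C$ in the universal cover $\widetilde\B(L)$, choose a generic Morse function and metric. The choices on different lifts are made independently. The generators of $C_n(L)$ are the critical points of these functions. A \emph{cascade} is a chain of nonconstant solutions of \eqref{eq:flow}, each taken modulo translation, joined by Morse trajectories.

\begin{prop}\label{prop:compact}
Moduli spaces of cascades of dimension at most three are compact up to breaking.
\end{prop}

\begin{proof}
Apply (A1) to a sequence of cascades. At all but finitely many times the slices converge in $C^0$. The frames converge on the intervals between these times. Since $V$ is bounded, the perturbation terms converge in $L^p_{\mathrm{loc}}$. By Lemma~\ref{lem:jump}, the limit is a broken cascade of jumping solutions.

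A bubble off the base line has $\kappa\geq\frac12$, and lowers the formal dimension by at least $2(n-1)$. Charge $k$ on the base line lowers it by $4(n-1)k$, and introduces at most $\dim J_k+1$ parameters. Any bubbling therefore lowers the dimension by at least four, and Lemma~\ref{lem:regular} excludes the limit.

It remains to consider a piece of the limit which lies in a component $C$ of $\mathcal C$. Its endpoints lie on different lifts, and range over a set of dimension at most $\dim C+\sum\dim J_{k_i}$. The unparametrized moduli space which it replaces has dimension at least $\dim C+4(n-1)\sum k_i-1$, with a further $2(n-1)$ for each bubble off the base line. So the codimension is again at least four. Generic Morse data on the different lifts exclude these limits too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Spectral flow and Morse index give a relative $\Z$-grading, which a deck transformation shifts by $4(n-1)$. Taking the Morse functions on different lifts to be small perturbations of one another, we have finitely many generators in each degree. By Lemma~\ref{lem:top}, the spaces of paths in $\widetilde\B(L)$ with fixed ends are connected and simply connected. So the determinant lines are orientable, and paths from a base connection give each generator an orientation line, compatibly with gluing. The signed count of isolated cascades defines $\partial$, and Proposition~\ref{prop:compact} and (A2) give $\partial^2=0$.

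Now take a cobordism, with a compact family of possibly broken metrics. On cylindrical regions we use the perturbations above. On collars adjoining them we add small elementary perturbations without the factor $\beta$. These depend on time and on the parameter, and are chosen inductively over the faces of the family.

An element of the universal cokernel vanishes on a collar. It vanishes on the ends by (A3), and on the unperturbed region by elliptic unique continuation. So we have regularity on every piece containing part of the base line, including at reducible and jumping solutions. The proof of Proposition~\ref{prop:compact} then applies. After a choice of lift to the universal covers, and of an orientation of the determinant line, we obtain chain maps and homotopies. The orientation exists by Lemma~\ref{lem:top}.

For product cobordisms these are continuation maps, and the usual homotopies show that they are equivalences. Hence $I_n(L)$ is independent of all choices. Translating the choices by a deck transformation gives the periodicity.
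\end{proof}

\section{The skein exact sequence}\label{sec:skein}

Extend the skein triple periodically, and let $S_{i,j}$ be the composite of band cobordisms from $L_i$ to $L_j$. We recall the following topology from \cite[\S7]{KM2}.

\begin{enumerate}
\item The surface $S_{2,0}$ has a connected summand $(S^4,\RP^2)$ with $\RP^2\cdot\RP^2=2$. The double cover of this summand is $\overline{\CP}{}^2$.
\item The surface $S_{3,0}$ meets a four-ball $Z$ in a twice-punctured $\RP^2$, with boundary a two-component unlink. Replacing this piece by two standard disks gives a product cobordism.
\item There is a pentagon of metrics on $S_{3,0}$. On its five sides the metric is broken along $(S^3,L_2)$, along $(S^3,L_1)$, along the two spheres from (1) for $S_{3,1}$ and $S_{2,0}$, and along $\partial Z$. On the last side the metric is fixed outside $Z$. Inside $Z$ it follows a path between the metrics broken along those two spheres.
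\end{enumerate}

The double cover $X$ of $Z$ is a neighborhood of two $(-1)$-spheres $E_1,E_2$ meeting once; compare \cite{Sca}. Equivariantly, it is the blow-up of $\C\times\CP^1$ at a real point, with complex conjugation as the involution and $E_1\cup E_2$ as the singular fiber.

A flat connection on $\partial Z$ is a pair $(v_1,v_2)\in S^n\times S^n$. Its conjugacy class is given by the angle $\theta\in[0,\pi]$ between the vectors. We need to find all least-energy instantons on $Z$. We do this by choosing the path of metrics so that a vanishing theorem holds.

\begin{lemma}\label{lem:metrics}
There is a family $g_a$, $0<a<1$, of conjugation-invariant K\"ahler metrics on $X$ with positive scalar curvature. They are exponentially asymptotic to a fixed cylinder on $S^1\times S^2$, and $E_1,E_2$ have areas $4\pi a$ and $4\pi(1-a)$. As $a\to0$ or $1$, they converge away from the shrinking sphere to a product metric on $\C\times\CP^1$.
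\end{lemma}

\begin{proof}
We use LeBrun's ansatz \cite{LeB}. If $W>0$ satisfies $W_{xx}+W_{yy}+(We^u)_{zz}=0$, there is a connection form $\vartheta$ for which
\[
We^u(dx^2+dy^2)+W\,dz^2+W^{-1}\vartheta^2
\]
is K\"ahler, with scalar curvature $-(u_{xx}+u_{yy}+(e^u)_{zz})/(We^u)$. A point source of strength $2\pi$ in the equation for $W$ gives a smooth isolated fixed point of the circle action.

Let $e^\phi(dx^2+dy^2)$ be a rotationally symmetric metric on $\C$ with curvature $K\geq0$ and a cylindrical end. For $-1<z<1$ put
\[
e^u=(1-z^2)e^\phi,\qquad W=(1-z^2)^{-1}+\Psi.
\]
The choice $\Psi=0$ gives the product with the round sphere. In general the equation becomes
\[
\Delta_\C\Psi+(1-z^2)\Psi_{zz}-4z\Psi_z-2\Psi=0.
\]
This is $(\Delta-2)\Psi=0$ on $\C\times S^4$, for functions depending only on the height $z$ in $S^4$.

Take the decaying solution with its source at the origin of $\C$ and at height $z=2a-1$. It is positive, is smooth at $z=\pm1$, and decays exponentially. The metric therefore closes up smoothly on the blow-up, and has scalar curvature $(2K+2)/((1-z^2)W)>0$. Since $z$ is the moment map, the areas are as stated. As $a\to0$ or $1$, the mass of the source in $\C\times S^4$ tends to zero, which gives the last assertion.
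\end{proof}

\begin{prop}\label{prop:model}
Reflection connections with flat limit on $Z$, or on the punctured summand in \textup{(1)}, have $\kappa\in\frac14+\Z$. For the metric $g_a$ there is exactly one instanton on $Z$ with $\kappa=\frac14$, up to isomorphism. It is regular, it has the same stabilizer as its limit, and with suitable orientations of the meridians its limit has $\theta=\pi a$.
\end{prop}

\begin{proof}
We first construct the instanton. The image of $H^2_c(X)$ in $H^2(X)$ is generated by the dual of $E_1$, and is negative definite. So the line bundle $\lambda$ with this Chern class has a unique finite-energy anti-self-dual connection. Its curvature wedges to zero with the K\"ahler form. By Stokes' theorem, its limiting holonomy around $S^1$ is a rotation through $\pm2\pi\,\mathrm{area}(E_1)/\mathrm{area}(\CP^1)=\pm2\pi a$.

Conjugation lifts to a real structure on $\lambda$. Thus $\lambda\oplus\R^{N-2}$ descends to an orbifold connection on $Z$ with reflections as isotropy, and with $\kappa=-\frac14c_1(\lambda)^2=\frac14$.

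The obstruction to a $\Pin$ structure is detected on the normal circle bundles over the real circles of $E_1$ and $E_2$. Along either circle the meridian is reversed, so the longitudinal holonomy must conjugate $v$ to $v^{-1}=-v$. An element of $\Pin(2)$ preserving the line of $v$ does this exactly when it reverses the perpendicular line. That line is the real part of $\lambda$, which is nonorientable because $\lambda$ has odd degree on $E_i$. So a $\Pin$ structure exists. There are two, and rotation of $\lambda$ through $\pi$ exchanges them. The same construction applies to $\overline{\CP}{}^2$. The first assertion now follows from Lemma~\ref{lem:top}, since the spaces of limits are connected.

Now let $A$ be any instanton with $\kappa=\frac14$, and pull it back to an $SO(N)$ instanton $\tilde A$ on $X$. On adjoint-valued self-dual forms, the Weitzenb\"ock term is $s/3-2W^+$. For a K\"ahler metric its eigenvalues are $0,s/2,s/2$. An $L^2$ harmonic self-dual form is therefore parallel, and so zero. Thus $\tilde A$ and $A$ are regular.

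Capping $X$ with $S^1\times B^3$ gives $\overline{\CP}{}^2$, and $\tilde A$ has charge $\frac12$. So the framed moduli space on $X$ is a manifold of dimension $2(N-2)$ near $\tilde A$, and the orbit of $\tilde A$ has at most this dimension. On the other hand, the stabilizer of $\tilde A$ centralizes every element $\xi$ of the holonomy algebra. For $N\geq9$, a nonzero adjoint orbit in $\mathfrak{so}(N)$ has dimension at least $2(N-2)$, with equality only for elements of rank two. It follows that every nonzero $\xi$ has rank two, and that all of them have the same centralizer algebra. As $X$ is simply connected, the holonomy group is the standard $SO(2)$.

So $\tilde A$ is the sum of a line bundle and a trivial bundle, and its energy shows that the line bundle is $\lambda^{\pm1}$. The involution negates $c_1(\lambda)$, so it acts on this summand by a real structure. Since the isotropy is a reflection, it acts trivially on the rest. Hence $A$ is the instanton already constructed.

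The product of its two limiting reflections is a rotation through $2\pi a$, so $\theta=\pi a$ after orienting the meridians suitably. The vectors $v_1,v_2$ span the plane of $\lambda$. Anything commuting with both commutes with $\Pin(2)$, which gives the assertion about stabilizers.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:triangle}]
Let $f_i\colon C_n(L_i)\to C_n(L_{i-1})$ be the band maps. We use the following criterion \cite[Lemma 4.2]{OS}, \cite[Lemma 7.1]{KM2}. Suppose that $j_i$ is a null-homotopy of $f_{i-1}f_i$, and that the resulting chain maps $j_{i-1}f_i\pm f_{i-2}j_i$ are quasi-isomorphisms. Then $C_n(L_i)$ is quasi-isomorphic to the cone of $f_{i-1}$. We leave the equations unperturbed on the pieces cut off in (1) and (2), which are disjoint from the base line.

Define $j_2$ by the interval of metrics on $S_{2,0}$ from the one broken along $(S^3,L_1)$ to the one which splits off $\RP^2$. On that summand $\kappa\geq\frac14$, so by \eqref{eq:index} the framed formal dimension is at least $2n-1$. The limit lies in $S^n$. Hence the other piece of a broken solution has dimension at least $n-1$ less than the whole. That piece is regular, so this end of the interval contributes nothing, and $j_2$ is a null-homotopy of $f_1f_2$.

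For the same reason, two sides of the pentagon contribute nothing. Two others give $j_2f_3$ and $f_1j_3$. It remains to show that the side broken along $\partial Z$ gives a quasi-isomorphism. We may work in a finite range of degrees.

By \eqref{eq:index}, the framed moduli space on $Z$ with $\kappa=\frac14$ has formal dimension $2n$ over the path of metrics. This is the dimension of $S^n\times S^n$. So the solution outside $Z$ lies in a zero-dimensional moduli space $M$, and larger $\kappa$ cannot occur. The set $M$ is finite. The loci $\theta=0,\pi$ have codimension $n$, so the angles of the points of $M$ form a finite subset $\Theta$ of $(0,\pi)$.

For the path of metrics on $Z$, take $g_a$ for $\epsilon\leq a\leq1-\epsilon$. Join its ends to the two broken metrics by changing the metric only near the small sphere. We claim that, for small $\epsilon$, no solution over these two end segments has its angle in $\Theta$. Otherwise let $\epsilon\to0$. Away from the shrinking sphere there is too little energy for bubbling or breaking. After removing a singular point, we obtain an instanton on $(B^4,\text{annulus})$ with $\kappa\leq\frac14$ and angle in $\Theta$. On this pair $\kappa$ is an integer, so the instanton is flat. But then $v_1=\pm v_2$, a contradiction.

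Over the middle segment, Proposition~\ref{prop:model} shows that the framed moduli space is regular, and maps diffeomorphically onto the connected set $\pi\epsilon\leq\theta\leq\pi(1-\epsilon)$ in $S^n\times S^n$. By compactness, the picture over $\Theta$ persists when the metrics are cut off to be exactly cylindrical far down the end. So every point of $M$ is matched exactly once, with a sign independent of the point.

The same holds if $Z$ is replaced by the ball with two disks, whose flat moduli space is $S^n\times S^n$. By (2), the last side therefore gives, up to sign, the map of a product cobordism with a broken metric. This is homotopic to a continuation map, and so is a quasi-isomorphism. The other values of $i$ are treated in the same way.
\end{proof}

\section{The hypercube of resolutions}\label{sec:cube}

Fix a diagram of $L$, and place $y$ above the projection plane. Index the resolutions $L_v$ by $v\in\{0,1\}^c$ using Khovanov's convention for $\overline L$, so that the band maps increase $v$. An $m$-dimensional face from $v$ to $w$ gives a surface $S_{vw}$. Translating its bands gives an $(m-1)$-dimensional family of metrics \cite[\S6]{KM2}, and hence a map $D_{vw}\colon C_n(L_v)\to C_n(L_w)$. Put $D_{vv}=\partial$.

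Choose lifts and orientations for the surfaces starting at the initial vertex. Composition then determines them on every face, compatibly with all composites. The boundary of each family consists of products of families for smaller faces. So, with the Koszul signs, $D=\sum D_{vw}$ is a differential on $\bigoplus_vC_n(L_v)$.

\begin{prop}\label{prop:cube}
This complex is quasi-isomorphic to $C_n(L)$.
\end{prop}

\begin{proof}
We resolve one crossing at a time. Apply the criterion of Section~\ref{sec:skein} to the three hypercubes formed from the crossings already resolved. The maps $f_i$ and $j_i$ are defined by the families of \cite[\S\S6--7]{KM2}, in which one or two bands are attached at the new crossing. The faces of these families are broken either along intermediate links or along a sphere splitting off $\RP^2$. The former give the required identities. The latter are empty, by the same dimension count as before. The map $j_{i-1}f_i\pm f_{i-2}j_i$ respects the filtration of the hypercube. At each vertex it is the quasi-isomorphism of Section~\ref{sec:skein}, so it is a quasi-isomorphism.
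\end{proof}

Orient each $L_v$ as the boundary of its checkerboard region, and join its $k_v$ circles to $y$ from above. This identifies $R_n(L_v)$ with $(S^n)^{k_v}$. Use perfect Morse functions on these manifolds. By Poincar\'e duality, the generators correspond to monomials $x_{i_1}\cdots x_{i_r}\Lambda^j$, where $j$ numbers the lift. Such a generator has Morse index $n(k_v-r)$. Up to overall shifts, its Khovanov gradings are $t=|v|$ and $q=k_v-2r+|v|$. The surfaces $S_{vw}$ are oriented and carry flat connections, so $\kappa$ is an integer on them. We number the lifts so that $\kappa$ is the change in $j$.

\begin{lemma}\label{lem:grading}
The differential $D$ lowers $nq/2-t-4(n-1)j$ by one. If $n\geq2c+\ell+8$, a nonzero matrix entry on a face of dimension $m\ge0$ has $m=4\kappa+1$ and $\Delta q=8\kappa$.
\end{lemma}

\begin{proof}
The capped surface has Euler characteristic $k_v+k_w-m$ and self-intersection zero. The framed moduli space over the family thus has dimension
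\[
4(n-1)\kappa+\tfrac n2(k_v+k_w-m)+m-1.
\]
Suppose the incoming and outgoing monomials have lengths $r$ and $r'$. They impose conditions of codimension $nr$ and $n(k_w-r')$. The resulting dimension is zero exactly when
\[
4(n-1)\kappa+m-1=n\,\Delta q/2 .
\]
This is the first assertion. Rewrite it as
\[
(n-1)\big(4\kappa-\Delta q/2\big)=\Delta q/2-m+1 .
\]
Since $k_v,k_w\leq c+\ell$, the right side has absolute value at most $\frac32c+\ell+1<n-1$. So both sides vanish.
\end{proof}

In particular $D_{vv}=0$, and only $\kappa=0$ contributes along an edge.

\begin{lemma}\label{lem:edges}
On each edge, $D_{vw}$ is up to sign the edge map of Khovanov's complex if $n$ is even, and of the odd complex if $n$ is odd.
\end{lemma}

\begin{proof}
The unperturbed solutions with $\kappa=0$ are flat. They form a product of one sphere for each component of $S_{vw}$, and are regular because the double cover is a standard one-handle or three-handle cobordism, which has no $L^2$ harmonic two-forms with flat coefficients. Small perturbations do not change the resulting correspondence.

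For a merge the correspondence induces the restriction $\Delta^*$ to the diagonal of $S^n\times S^n$, which identifies $x_1$ with $x_2$. For a split it induces the Gysin map $\Delta_!$. This lifts a class and multiplies it by the class $\pm(x_1+(-1)^nx_2)$ of the diagonal. These are the maps of \cite{Kh} and \cite{ORS}.
\end{proof}

The signs require a further argument when $n$ is odd. We recall the rule of \cite{ORS}. One fixes an arrow at each crossing, and this fixes the sign of each split map. On a square with nonzero composites, the edge signs must make the square anticommute. The composites vanish only for a circle with two linked arcs. Such a square has type $X$ or $Y$, and reversing either arrow exchanges the types. One requires the product of the four edge signs to take one value on all squares of type $X$, and the opposite value on all squares of type $Y$. Any such edge assignment gives $\Kh'$ \cite[Theorem 1.3]{ORS}.

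\begin{lemma}\label{lem:signs}
For each $j$, the edge maps form a complex whose homology is $K_n(\overline L)$.
\end{lemma}

\begin{proof}
Every square anticommutes, because $D^2=0$. If $n$ is even, all composites are nonzero, so the signs are a Khovanov sign assignment.

Let $n$ be odd, and consider a square of type $X$ or $Y$. The product $\sigma$ of its four edge signs is independent of the orientation chosen at each vertex. It is determined by the gluing isomorphisms of determinant lines along the two routes around the square, so it is unchanged by isotopy.

Push the circles which do not meet the two arcs below the plane, with outer circles lower than inner ones. They can then be shrunk and moved far away without crossing the base paths. Each now contributes a factor $S^n$ to every flat moduli space in the square. By excision it contributes the same factor to the determinant lines along both routes. Removing these circles therefore does not change $\sigma$. Nor does reversing the checkerboard orientation, which replaces every vector $v$ by $-v$ and acts trivially on cohomology.

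We are left with a single circle with two linked arcs. Without arrows, this configuration is unique up to planar isotopy. Reversing an arrow negates exactly one of the four reference maps, and so negates $\sigma$. Thus $\sigma$ depends only on the type, and takes opposite values on the two types.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Filter the complex of Proposition~\ref{prop:cube} by $|v|$. The filtration is finite, so the spectral sequence converges to $I_n(L)$. Lemmas~\ref{lem:edges} and~\ref{lem:signs} identify the $E_2$ term, and Lemma~\ref{lem:grading} gives the degrees.

By the same lemma, $D$ preserves $q-8j$ and raises $t-4j$ by one. Both gradings therefore pass to every page. Since $d_r$ raises $t$ by $r$, it can be nonzero only if $r=4k+1$, and it then raises $j$ by $k$ and $q$ by $8k$. All the complexes are free over $\Z$, so the argument also applies with field coefficients.
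\end{proof}

\section{Calculations}\label{sec:calc}

\begin{proof}[Proof of Corollary~\ref{cor:iso}]
The hypothesis leaves no room for a differential, and each class in $K_n(\overline L;\F)$ appears once in any $4(n-1)$ consecutive degrees. If $R_n(L)$ is nondegenerate, we may take $h=0$ and filter $C_n(L)\otimes\Z/2$ by the Chern--Simons functional. The first page consists of one copy of $H_*(R_n(L);\Z/2)$ for each period. The inequality follows, since mirroring preserves the dimension of Khovanov homology.
\end{proof}

Two-bridge knots show how the parity of $n$ accounts for the difference between the two theories. Let $K$ be such a knot, with determinant $d$. Its group is generated by two meridians, so every point of $R_n(K)$ has image in a copy of $\Pin(2)$. There is one abelian orbit, which is a sphere $S^n$. There are $(d-1)/2$ binary dihedral orbits \cite{Kla}, each a copy of the unit tangent bundle of $S^n$. The homology of this bundle is $\Z^2\oplus\Z/2$ when $n$ is even, and $\Z^4$ when $n$ is odd. Hence
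\[
H_*(R_n(K))\cong
\begin{cases}
\Z^{d+1}\oplus(\Z/2)^{(d-1)/2}& n\text{ even},\\
\Z^{2d}& n\text{ odd}.
\end{cases}
\]
As ungraded groups, these are $\Kh(K)$ and $\Kh'(K)$. For $n=2$ and torus knots of type $(2,d)$, the coincidence was observed in \cite{KM1}. For the trefoil we recover the ranks $4$ and $6$ noted in \cite{ORS}. They differ because the Euler characteristic of $S^n$ is $2$ in the first case and $0$ in the second.

\end{document}
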